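\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{QUE}{Question}
\newcommand\pw{\operatorname{pw}}
\newcommand\HH{\mathcal H}
\newcommand\F{\mathbb F}

\begin{document}
\title[Trees in graphs of large linear rank-width]{Graphs of large linear rank-width contain every tree as a vertex-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph has linear rank-width at most $w$ if its vertices can be ordered so that the adjacency matrix between each prefix and the remaining vertices has binary rank at most $w$. Kant\'e and Kwon conjectured that, for each tree $T$, every graph of sufficiently large linear rank-width has a vertex-minor isomorphic to $T$.

We prove this conjecture. For graphs of bounded rank-width, our bound is polynomial in the height of a complete binary tree containing $T$ as a minor. The same proof works for matroids, representable or not: a matroid of bounded branch-width and large path-width has, as a minor, the cycle matroid of a large binary tree with an apex vertex or the dual of that matroid. As a corollary, we characterize the minor-closed classes of linear codes over a finite field that have bounded trellis-width.

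Our approach uses the boundary spaces of a branch-decomposition to construct obstructions; such spaces also appear in Jeong, Kim, and Oum's construction of linear layouts.
\end{abstract}
\maketitle

\section{Introduction}

A linear layout certifies that a graph, a matroid, or a code has small width. What certifies that every layout is wide? For the path-width of graphs, Robertson and Seymour~\cite{RS83} gave the answer: a minor-closed class has bounded path-width if and only if it excludes a tree.

The counterpart of path-width for dense graphs is linear rank-width. For a set $X$ of vertices of a graph $G$, the \emph{cut-rank} $\rho_G(X)$ is the rank over $GF(2)$ of the adjacency matrix between $X$ and $V(G)-X$. The \emph{linear rank-width} of $G$ is the least $w$ such that some ordering of $V(G)$ has all prefixes of cut-rank at most $w$. Replacing orderings by subcubic trees gives \emph{rank-width}~\cite{OS06}.

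The \emph{local complementation} at a vertex $v$ complements the subgraph induced on the neighbors of $v$; the result is written $G*v$. Two graphs are \emph{locally equivalent} if they are related by a sequence of local complementations. A \emph{vertex-minor} of $G$ is an induced subgraph of a graph locally equivalent to $G$. Neither width parameter increases when we take a vertex-minor~\cite{Oum05}.

Trees have unbounded linear rank-width, because on trees it equals path-width~\cite{AK15}. Kant\'e and Kwon~\cite{KK18} conjectured that trees are the only obstruction. The closest earlier results known to us are the following.
\begin{itemize}
\item Kant\'e and Kwon~\cite{KK18} proved their conjecture for graphs of rank-width at most $1$, and more generally for graphs whose prime induced subgraphs have bounded linear rank-width.
\item The grid theorem of Geelen, Kwon, McCarty, and Wollan~\cite{GKMW23} reduces the conjecture to graphs of bounded rank-width.
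\item Kwon, McCarty, Oum, and Wollan~\cite{KMOW21} proved that excluding a path as a vertex-minor bounds rank-depth. This gives the conjecture for paths.
\item Boja\'nczyk and Ohlmann~\cite{BO25} proved that a class of bounded clique-width and unbounded linear clique-width produces all trees under a monadic second-order transduction. A transduction may do far more than take a vertex-minor.
\end{itemize}

\subsection*{Our contribution}
We prove the conjecture in full.

\begin{THM}\label{thm:graph}
For every tree $T$ there is an integer $w$ such that every graph of linear rank-width greater than $w$ has a vertex-minor isomorphic to $T$.
\end{THM}

Let $T_h$ be the complete binary tree of height $h$, so that $T_0$ is a single vertex. When the rank-width is bounded, we obtain an explicit bound.

\begin{THM}\label{thm:explicit}
Let $k\ge1$ and $h\ge0$. Every graph of rank-width at most $k$ and linear rank-width greater than $k(40k(h+1))^k$ is locally equivalent to a graph having a subdivision of $T_h$ as an induced subgraph.
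\end{THM}

\subsection*{Extension to matroids}
The \emph{path-width} and \emph{branch-width} of a matroid $M$ on $E$ are defined in the same way from $\lambda_M(X)=r(X)+r(E-X)-r(E)$. For a tree $T$, let $T^+$ be obtained by adding one vertex adjacent to all vertices of $T$. We write $M(T^+)$ for its cycle matroid and $M^*(T^+)$ for the dual.

\begin{THM}\label{thm:matroid}
Let $k\ge1$ and $h\ge0$. Every matroid of branch-width at most $k$ and path-width greater than $k(40k(2h+1))^k$ has a minor isomorphic to $M(T_h^+)$ or $M^*(T_h^+)$.
\end{THM}

No representation is assumed here. The bound on branch-width cannot be omitted, as the uniform matroids $U_{n,2n}$ show. Over a finite field it can.

\begin{COR}\label{cor:field}
Let $\F$ be a finite field. A minor-closed class of $\F$-representable matroids has bounded path-width if and only if, for some $h$, it contains neither $M(T_h^+)$ nor $M^*(T_h^+)$.
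\end{COR}

The trellis-width of a linear code is the path-width of its matroid~\cite{Kas08}. So Corollary~\ref{cor:field} identifies the codes that force a large trellis under every permutation of the coordinates. The closest earlier result concerns graphs. Dang and Thomas~\cite{DT17}, and Huynh, Joret, Micek, and Wood~\cite{HJMW20}, proved that a $2$-connected graph of large path-width contains a prescribed apex-forest or a prescribed outerplanar graph as a minor.

\subsection*{Proof overview}
Jeong, Kim, and Oum~\cite{JKO17} compute an optimal linear layout from a branch-decomposition. Their key idea is that a set interacts with its complement only through a boundary space of small dimension. The width of a layout splits into an inner part and a trace on this space. Along a chain of sets the trace is monotone, so it changes only a bounded number of times. They use this to compress partial layouts. A similar monotonicity appears in our proof, where we erase the trace of a set while keeping most of its inner width; their typical sequences are not needed.

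Call a set \emph{heavy} if it has large path-width. Fix a vertex $v$ and descend through the heavy sets of the branch-decomposition. If $v$ contributes to the boundary of all of them, then deleting $v$ lowers all their boundary dimensions, and we apply induction. Otherwise, local complementations remove all edges between $v$ and some heavy set. Each repetition lowers the dimension of the trace by one. Thus every heavy set with a small boundary contains a heavy \emph{core} with no neighbors outside that set.

Next we fix two vertices $s,t$ and pack as many disjoint sets with cores as possible. If all of them separate $s$ from $t$, then they are arranged in a line, which gives a layout of small width. Hence some path from $s$ to $t$ stays away from a heavy set. This lets us branch, and repeated branching gives the tree.

Growing an induced subgraph while keeping heavy sets attached at its ends is an idea from the ``brooms'' of~\cite{KMOW21}. Gollin, Hendrey, Mayhew, and Oum~\cite{GHMO21} carried that idea to arbitrary matroids through fundamental graphs, and we treat matroids in the same way.

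Section~\ref{sec:prelim} sets up a common language for graphs and matroids. Section~\ref{sec:cores} constructs cores, Section~\ref{sec:path} finds the path, and Section~\ref{sec:tree} builds the tree. Sections~\ref{sec:graph} and~\ref{sec:matroid} deduce the results above, and Section~\ref{sec:disc} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple. Two disjoint vertex sets are \emph{anticomplete} if no edge joins them. A vertex set is \emph{connected} if it is nonempty and induces a connected subgraph. We write $N(C)$ for the set of vertices outside $C$ having a neighbor in $C$.

\subsection{Presentations}
A \emph{presentation} $G$ on a finite set $V$ is an object of one of two kinds.
\begin{enumerate}[(a)]
\item A graph on $V$. Here $\rho_G$ is the cut-rank function, the \emph{restriction} $G[W]$ is the induced subgraph, and a \emph{move inside $X$} is a local complementation at a vertex of $X$.
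\item A pair $(M,B)$, where $M$ is a matroid on $V$ and $B$ is a basis. Adjacency refers to the \emph{fundamental graph}, in which $x\in B$ and $y\notin B$ are adjacent if $B-x+y$ is a basis. Here $\rho_G=\lambda_M$ and
\[G[W]=\bigl(M/(B-W)\setminus(V-B-W),\;B\cap W\bigr).\]
A \emph{move inside $X$} replaces $B$ by $B\triangle\{x,y\}$ for adjacent $x,y\in X$.
\end{enumerate}
A presentation is \emph{$X$-equivalent} to $G$ if it arises from $G$ by moves inside $X$, and \emph{equivalent} to $G$ if it is $V$-equivalent to $G$. We write $G-v$ for $G[V-v]$. For disjoint $S,X\subseteq V$, let
\[\rho_G(S,X)=\rho_{G[S\cup X]}(S).\]
For a graph, this is the dimension of the space of neighborhoods that $X$ induces on $S$, that is, of the trace of $X$ on the boundary space of $S$. We omit the subscript when it is clear.

The following facts are standard; for matroids, compare~\cite{GGK00}.

\begin{PROP}\label{prop:basic}
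Let $G$ be a presentation.
\begin{enumerate}[(i)]
\item Moves preserve the function $X\mapsto\rho_G(X)$. The graph of $G[W]$ is the subgraph induced on $W$. Moves inside $W$ commute with restriction to $W$.
\item $\rho(S,X)$ is symmetric and nondecreasing in each argument, and $\rho(\{v\},X)\le1$. Moreover, $\rho(S,X)=0$ if and only if $S$ and $X$ are anticomplete.
\item $\rho(S_1,X_1)+\rho(S_2,X_2)\ge\rho(S_1\cap S_2,X_1\cup X_2)+\rho(S_1\cup S_2,X_1\cap X_2)$.
\item If $z\notin X$ has no neighbor in $X$, then $z$ has the same neighbors in every presentation $X$-equivalent to $G$.
\end{enumerate}
\end{PROP}
\begin{proof}
For graphs, the invariance of cut-rank is in~\cite{Oum05}, and (iii) is the submodular inequality for ranks of submatrices~\cite{OS06}. The rest is immediate.

For matroids, (i) holds because a move changes only the basis, and a move inside $W$ does not change $B-W$. Put
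\[d(S,X)=r\bigl((B-S)\cup(X-B)\bigr)-|B-S|.\]
The rank formula for a minor gives $\rho(S,X)=d(S,X)+d(X,S)$. The function $d$ is nondecreasing in each argument, and it satisfies the inequality in (iii) by the submodularity of $r$. This gives (iii) and monotonicity. A single element has connectivity at most $1$, and the components of a matroid are those of its fundamental graph. This gives the rest of (ii). In (iv), a move inside $X$ leaves the fundamental circuit or cocircuit of $z$ unchanged.
\end{proof}

We will use the following consequences without comment. The function $\rho(S,X)$ is subadditive in each argument. The function $\rho(X)$ is symmetric and submodular, so both $\rho(X\cup Y)$ and $\rho(X-Y)$ are at most $\rho(X)+\rho(Y)$. We have $\rho_{G[W]}(X\cap W)\le\rho_G(X)$. A presentation equivalent to a connected one is connected. Finally,
\begin{equation}\label{eq:comp}
\rho(Z)\le\rho(X)\quad\text{if $Z$ is the vertex set of a component of $G[X]$,}
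\end{equation}
because $\rho(Z)=\rho(Z,V-X)$.

The next lemma says that a vertex which is redundant for the boundary of $Y$ can be detached from $Y$.

\begin{LEM}\label{lem:detach}
Let $v\notin Y$ and suppose that $\rho_{G-v}(Y)=\rho_G(Y)$. Then $v$ has no neighbor in $Y$ in some presentation $(V-v)$-equivalent to $G$.
\end{LEM}
\begin{proof}
First let $G$ be a graph. In the adjacency matrix between $V-Y$ and $Y$, the row of $v$ is a sum of other rows. So there is a set $U$ with $v\in U\subseteq V-Y$ such that each vertex of $Y$ has an even number of neighbors in $U$. Among all $(V-v)$-equivalent graphs and all such sets $U$, choose a pair with $|U|$ minimum. We must show that $U=\{v\}$.

Suppose that $u\in U-v$. By minimality, $u$ has a neighbor $y\in Y$. If $u$ has an even number of neighbors in $U$, apply the local complementation at $y$. Since $|N(y)\cap U|$ is even, each vertex of $Y$ still has an even number of neighbors in $U$. The adjacency of $u$ is reversed on the odd set $(N(y)\cap U)-u$. So we may assume that $|N(u)\cap U|$ is odd.

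Now apply the local complementation at $u$. A vertex of $Y$ not adjacent to $u$ keeps its even number of neighbors in $U-u$. A vertex of $Y$ adjacent to $u$ had an odd number of neighbors in $U-u$, and its adjacency is reversed on the odd set $N(u)\cap U$. Thus $U-u$ has the required property, a contradiction.

Next let $G=(M,B)$. By duality we may assume that $v\notin B$. The hypothesis then says that $r(V-Y-v)=r(V-Y)$. So there is a circuit $C$ with $v\in C\subseteq V-Y$. Extend $C-v$ to a basis $B'$ of $M\setminus v$. Single exchanges in $M\setminus v$ transform $B$ into $B'$, and these are moves inside $V-v$. With respect to $B'$, the neighbors of $v$ are the elements of $C-v$.
\end{proof}

\subsection{Path-width of a presentation}
For $X\subseteq V$, let $\omega_G(X)$ be the least $w\ge0$ such that $X$ has an ordering in which every prefix $P$, including $X$ itself, satisfies $\rho_G(P)\le w$. This number is preserved by moves. Put $\pw(G)=\omega_G(V)$. This is the linear rank-width of a graph and the path-width of a matroid.

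\begin{LEM}\label{lem:pw}
Let $G$ be a presentation and $X,W\subseteq V$.
\begin{enumerate}[(i)]
\item $\omega_{G[W]}(X\cap W)\le\omega_G(X)$. In particular, $\pw(G[W])\le\pw(G)$.
\item $\pw(G[X])\le\omega_G(X)\le\pw(G[X])+\rho(X)$.
\item If $G'$ is equivalent to $G$, then $\pw(G'[X])\ge\pw(G[X])-\rho(X)$.
\item If $\emptyset=E_0\subseteq E_1\subseteq\cdots\subseteq E_m=V$ and $Y_i=E_i-E_{i-1}$, then
\[\pw(G)\le\max_i\bigl(\rho(E_{i-1})+\rho(Y_i)+\pw(G[Y_i])\bigr).\]
\item $\pw(G)$ is the maximum of $\pw(G[C])$ over the components $C$ of $G$, and $\pw(G)\le\pw(G-v)+1$ for each $v$.
\end{enumerate}
\end{LEM}
\begin{proof}
For (i), restrict an ordering. For $P\subseteq X$ we have
\[\rho_{G[X]}(P)\le\rho_G(P)\le\rho(P,X-P)+\rho(P,V-X)\le\rho_{G[X]}(P)+\rho(X).\]
This gives (ii), and (iii) follows because $\omega$ is preserved by moves. For (iv), concatenate orderings of $Y_1,\ldots,Y_m$ attaining $\omega_G(Y_i)$, and use (ii). The first part of (v) follows from (i) and (iv). The second follows from $\pw(G)\le\omega_G(V-v)$ and (ii).
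\end{proof}

\subsection{Hierarchies}
A \emph{hierarchy} $\HH$ on $V$ is the family of leaf sets of the subtrees of a rooted binary tree whose leaves are the elements of $V$. Two members are nested or disjoint. The \emph{width} of $\HH$ in $G$ is the maximum of $\rho_G(D)$ over $D\in\HH$. Rooting a branch-decomposition of width at most $k$ gives a hierarchy of width at most $k$.

For nonempty $W\subseteq V$, the family $\HH|W$ of nonempty sets $D\cap W$ with $D\in\HH$ is a hierarchy on $W$. Its width in $G[W]$ is at most that of $\HH$ in $G$. If $C\in\HH|W$, then $\HH|C\subseteq\HH|W$.

\begin{LEM}\label{lem:members}
Let $\HH$ have width at most $k$ in $G$, let $q\ge0$, and suppose that $\pw(G)>q+2k$.
\begin{enumerate}[(i)]
\item For each $v\in V$ there is $D\in\HH$ with $v\notin D$ and $\pw(G[D])>q$.
\item There are disjoint $D,D'\in\HH$ with $\pw(G[D])>q$ and $\pw(G[D'])>q$.
\end{enumerate}
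\end{LEM}
\begin{proof}
Let $\{v\}=E_1\subset\cdots\subset E_m=V$ be the members containing $v$. Each difference $E_i-E_{i-1}$ is a member, so (i) follows from Lemma~\ref{lem:pw}(iv).

For (ii), take a minimal member $D$ with $\pw(G[D])>q$, and apply (i) to some $v\in D$. The member obtained does not contain $D$. By minimality it is not contained in $D$ either.
\end{proof}

\section{Cores}\label{sec:cores}

\subsection{The induction}
Fix integers $k\ge1$ and $h\ge0$. A presentation is \emph{free} if no equivalent presentation has a subdivision of $T_h$ as an induced subgraph. For integers $j,p\ge0$, a hierarchy $\HH$ has \emph{type $(j,p)$} in $G$ if its width is at most $k$ and
\[\rho_G(D)\le j\quad\text{for every $D\in\HH$ with $\omega_G(D)>p$.}\]
Freeness and type are both inherited under moves and restrictions, by Proposition~\ref{prop:basic}(i) and Lemma~\ref{lem:pw}(i). Put $c_j=k(40k(h+1))^j$.

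\begin{PROP}\label{prop:main}
If a free presentation $G$ has a hierarchy of type $(j,p)$, then $\pw(G)\le p+c_j$.
\end{PROP}

We use induction on $j$, for all $p$ simultaneously. Let $j=0$. By Lemma~\ref{lem:pw}(v), we may assume that $G$ is connected and has at least two vertices. Then $V$ is the disjoint union of two members $D_1,D_2$. Both have $\rho(D_i)>0$, so $\omega(D_i)\le p$. Ordering $D_1$ before $D_2$ gives $\pw(G)\le p+k=p+c_0$.

\emph{Until the end of Section~\ref{sec:tree}, we fix $j\ge1$ and $p\ge0$, and we assume Proposition~\ref{prop:main} for $j-1$ and all thresholds.} A presentation is \emph{admissible} if it is free and is given with a hierarchy $\HH$ of type $(j,p)$. We keep $\HH$ under moves and restrict it along with $G$. Put
\[\Delta=c_{j-1}+3k.\]

\subsection{Erasing a trace}
The induction hypothesis is invoked only in the next lemma.

\begin{LEM}\label{lem:one}
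Let $G$ be admissible, $v\notin X$, and $q\ge p$. If $\pw(G[X])>q+\Delta$, then there are a presentation $G'$ that is $X$-equivalent to $G$ and a set $Y\in\HH|X$ such that $\pw(G'[Y])>q$ and $v$ has no neighbor in $Y$ in $G'$.
\end{LEM}
\begin{proof}
By Proposition~\ref{prop:basic}(i), we may assume that $V=X\cup\{v\}$. Lemma~\ref{lem:members}(i) gives $W\in\HH$ with $v\notin W$ and
\begin{equation}\label{eq:W}
\pw(G[W])>q+k+c_{j-1}.
\end{equation}
We claim that some member $Y\subseteq W$ satisfies $\omega_G(Y)>q+k$ and $\rho_{G-v}(Y)=\rho_G(Y)$.

Suppose not. Let $Y\subseteq W$ be a member with $\omega_{G[W]}(Y)>q+k$. Then $\omega_G(Y)>q+k\ge p$, and so
\[\rho_{G[W]}(Y)\le\rho_{G-v}(Y)\le\rho_G(Y)-1\le j-1.\]
Thus $\HH|W$ has type $(j-1,q+k)$ in the free presentation $G[W]$. The induction hypothesis contradicts \eqref{eq:W}. This proves the claim.

Apply Lemma~\ref{lem:detach} to $v$ and $Y$ to obtain $G'$. By Lemma~\ref{lem:pw}(ii),
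\[\pw(G'[Y])\ge\omega_G(Y)-\rho_G(Y)>q.\qedhere\]
\end{proof}

\begin{LEM}\label{lem:isolate}
Let $G$ be admissible and $q\ge p$. Let $S,X$ be disjoint sets with $\rho(S,X)\le c$ and $\pw(G[X])>q+c\Delta$. Then there are a presentation $G'$ that is $X$-equivalent to $G$ and a set $C\in\HH|X$ such that $\pw(G'[C])>q$ and $C$ is anticomplete to $S$ in $G'$.
\end{LEM}
\begin{proof}
We use induction on $c$. If $X$ is anticomplete to $S$, take $C=X$. Otherwise $c\ge1$, and some $v\in S$ has a neighbor in $X$. Lemma~\ref{lem:one} gives an $X$-equivalent presentation $G_1$ and a set $Y\in\HH|X$ with
\[\pw(G_1[Y])>q+(c-1)\Delta\quad\text{and}\quad\rho_{G_1}(\{v\},Y)=0.\]
Moves inside $X$ preserve $\rho(S,X)$ and $\rho(\{v\},X)$. Hence Proposition~\ref{prop:basic}(iii) gives
\[\rho_{G_1}(S,Y)\le\rho_{G_1}(S,X)+\rho_{G_1}(\{v\},Y)-\rho_{G_1}(\{v\},X)\le c-1.\]
Apply the induction hypothesis to $G_1$, $S$, and $Y$, and recall that $\HH|Y\subseteq\HH|X$.
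\end{proof}

\subsection{Two disjoint cores}
A \emph{$q$-core} of a set $X$ in $G$ is a connected set $C\subseteq X$ that is anticomplete to $V-X$ and has $\pw(G[C])>q$. By Proposition~\ref{prop:basic}(iv),
\begin{equation}\label{eq:core}
\text{a $q$-core of $X$ remains a $q$-core of $X$ after moves inside $V-X$.}
\end{equation}

It is important in the next lemma that the bound on $\rho(Y_i)$ does not depend on $c$.

\begin{LEM}\label{lem:two}
Let $G$ be admissible and $q\ge p$. Suppose that $\rho(Y)\le c$ and
\[\pw(G[Y])>q+(c+k)\Delta+3k.\]
Then there are disjoint sets $Y_1,Y_2\subseteq Y$ with $\rho(Y_1),\rho(Y_2)\le k$ that both have $q$-cores in one presentation $Y$-equivalent to $G$.
\end{LEM}
\begin{proof}
Apply Lemma~\ref{lem:isolate} to $V-Y$ and $Y$. After moves inside $Y$, some $Y_0\in\HH|Y$ is anticomplete to $V-Y$ and has path-width greater than $q+k\Delta+3k$. By Lemma~\ref{lem:members}(ii), there are disjoint $Y_1,Y_2\in\HH|Y_0$, each of path-width greater than $q+k\Delta+k$. These sets belong to $\HH|Y$ and are anticomplete to $V-Y$. Therefore
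\[\rho(Y_i)\le\rho(Y_i,Y-Y_i)+\rho(Y_i,V-Y)\le k.\]

Apply Lemma~\ref{lem:isolate} to $V-Y_1$ and $Y_1$, and take a component of maximum path-width of the resulting set. This is a $q$-core of $Y_1$. By Lemma~\ref{lem:pw}(iii), the set $Y_2$ still has path-width greater than $q+k\Delta$. So moves inside $Y_2$ produce a $q$-core of $Y_2$ in the same way. The first core survives by \eqref{eq:core}.
\end{proof}

\section{A path that avoids a core}\label{sec:path}

Put $\Lambda=3k\Delta+6k$.

\begin{PROP}\label{prop:path}
Let $G$ be connected and admissible, let $s,t$ be distinct vertices, and let $q\ge p$. Suppose that $\pw(G)>q+\Lambda$. Then some presentation $H$ that is $(V-\{s,t\})$-equivalent to $G$ has an induced path $Q$ from $s$ to $t$ and a connected set $C$ such that $\pw(H[C])>q$ and $C$ is disjoint from and anticomplete to $Q$.
\end{PROP}
\begin{proof}
A \emph{shell} of a presentation is a connected set $X\subseteq V-\{s,t\}$ that has $\rho(X)\le k$ and has a $q$-core. Among all presentations $(V-\{s,t\})$-equivalent to $G$, choose $H$ and pairwise disjoint shells $X_1,\ldots,X_m$ of $H$ with $m$ maximum. Possibly $m=0$. If some path from $s$ to $t$ avoids some $X_i$, then a shortest such path and a $q$-core of $X_i$ satisfy the conclusion. So assume that every $X_i$ separates $s$ from $t$ in $H$. We will show that $\pw(H)\le q+\Lambda$.

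We first claim that if $Y\subseteq V-\{s,t\}$ has $\rho(Y)\le2k$ and meets at most one of $X_1,\ldots,X_m$, then
\begin{equation}\label{eq:slice}
\pw(H[Y])\le q+3k\Delta+3k.
\end{equation}
Otherwise, Lemma~\ref{lem:two} gives a presentation $H'$ that is $Y$-equivalent to $H$, and disjoint sets $Y_1,Y_2\subseteq Y$ with $\rho(Y_i)\le k$ that have $q$-cores in $H'$. By \eqref{eq:core}, each $X_i$ disjoint from $Y$ also has a $q$-core in $H'$. We now have at least $m+1$ disjoint sets with $q$-cores. Replace each of them by the component of its restriction in $H'$ that contains its core. By \eqref{eq:comp}, these components are shells of $H'$. This contradicts the choice of $m$ and proves the claim.

Next we arrange the shells in a line. Let $Z_i$ be the vertex set of the component of $H[V-X_i]$ containing $t$. Then $s\notin Z_i$, and $\rho(Z_i)\le\rho(V-X_i)\le k$ by \eqref{eq:comp}. For $l\ne i$, the connected set $X_l$ is either contained in $Z_i$ or disjoint from it.

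Fix a path from $s$ to $t$ in $H$, and number the shells in the order of their last vertices on this path. Let $i<l$. The part of the path after its last vertex in $X_i$ lies in $Z_i$ and meets $X_l$. So $X_l\subseteq Z_i$.

Suppose that also $X_i\subseteq Z_l$. Consider the first vertex of the path in $X_i\cup X_l$. If it lies in $X_i$, then $s\in Z_l$. If it lies in $X_l$, then $s\in Z_i$. Both are impossible. Thus $Z_l$ is disjoint from $X_i$, and it follows that $Z_l\subseteq Z_i$.

Put $Z_0=V-s$ and $Z_{m+1}=\{t\}$. We have a chain
\[\emptyset\subseteq Z_{m+1}\subseteq Z_m\subseteq\cdots\subseteq Z_0\subseteq V\]
of sets on which $\rho$ is at most $k$, and $X_l\subseteq Z_{l-1}-Z_l$ for $1\le l\le m$. Each difference $Y=Z_{l-1}-Z_l$ with $1\le l\le m+1$ avoids $s$ and $t$, has $\rho(Y)\le2k$, and meets at most one of $X_1,\ldots,X_m$. So it satisfies \eqref{eq:slice}. The two other differences are single vertices. Lemma~\ref{lem:pw}(iv) now gives
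\[\pw(G)=\pw(H)\le k+2k+(q+3k\Delta+3k)=q+\Lambda,\]
a contradiction.
\end{proof}

\section{Growing a tree}\label{sec:tree}

In this section we alternate moves with restrictions, and we keep the name $G$ for the current presentation. By Proposition~\ref{prop:basic}(i), all restrictions can be postponed to the end.

A \emph{bristle at $u$} is a connected set $C$ with $N(C)=\{u\}$. By Proposition~\ref{prop:basic}(iv), moves inside a bristle change only adjacencies within $C\cup\{u\}$. So we can work in the connected presentation $G[C\cup\{u\}]$, using moves that avoid $u$, without disturbing the rest of $G$.

\begin{LEM}\label{lem:stem}
Let $G$ be connected and admissible, $v\in V$, and $q\ge p$. Suppose that $\pw(G)>q+\Delta+1$. Moves inside $V-v$ and a restriction turn $G$ into an induced path from $v$ to a vertex $u\ne v$, together with a bristle at $u$ that is disjoint from the path and has path-width greater than $q$.
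\end{LEM}
\begin{proof}
We have $\pw(G-v)>q+\Delta$. By Lemmas~\ref{lem:one} and~\ref{lem:pw}(v), after moves inside $V-v$ there is a connected set $C\subseteq V-v$ with $\pw(G[C])>q$ and $v\notin N(C)$. The presentation is still connected. Restrict it to $C$ and a shortest path from $v$ to $N(C)$.
\end{proof}

An \emph{$i$-tree planted at $v$} is obtained from a subdivision of $T_i$ by adding a path of length at least $2$ from a new vertex $v$ to the root of $T_i$. We call this path the \emph{stem}. Put
\[\Theta=2(\Delta+1)+\bigl((k+1)\Delta+3k\bigr)+\Lambda=(4k+3)\Delta+9k+2.\]

\begin{PROP}\label{prop:grow}
Let $G$ be connected and admissible, $v\in V$, and $i\ge0$. If $\pw(G)>p+(i+1)\Theta$, then some presentation $(V-v)$-equivalent to $G$ has an induced $i$-tree planted at $v$.
\end{PROP}
\begin{proof}
We use induction on $i$. Put $q=p+i\Theta$.

\smallskip\noindent\textbf{The stem.}
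Apply Lemma~\ref{lem:stem} twice, the second time inside the first bristle together with its attachment vertex. We obtain an induced path $P$ of length at least $2$ from $v$ to a vertex $s$, and a bristle $C_0$ at $s$ with
\[\pw(G[C_0])>q+\Lambda+(k+1)\Delta+3k.\]
If $i=0$, then $P$ is the required tree. So let $i\ge1$.

\smallskip\noindent\textbf{The first branch.}
Apply Lemma~\ref{lem:two} in $G_0=G[C_0\cup\{s\}]$, with $Y=C_0$, $c=1$, and threshold $q+\Lambda$. After moves inside $C_0$, there are disjoint connected sets $C_1,C_2\subseteq C_0$, each of path-width greater than $q+\Lambda$. They are anticomplete to each other and to $s$.

In the connected presentation $G_0$, take a shortest path $R_1$ from $s$ to $N(C_1\cup C_2)$. By symmetry, assume that its last vertex has a neighbor in $C_1$. Then take a shortest path $R_2$ in $G_0$ from $V(R_1)\cup C_1$ to $N(C_2)$, and let $t$ be its last vertex. The path $R_2$ may consist of the last vertex of $R_1$ alone. The set
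\[W=V(R_1)\cup C_1\cup V(R_2)\]
is connected and disjoint from $C_2$. Its only vertex with a neighbor in $C_2$ is $t$, and $t\ne s$. Restrict to $V(P)\cup W\cup C_2$. Now $C_2$ is a bristle at $t$, and $\pw(G[W])\ge\pw(G[C_1])>q+\Lambda$.

\smallskip\noindent\textbf{The second branch.}
Apply Proposition~\ref{prop:path} to $G[W]$, $s$, and $t$. Its moves lie inside $W-\{s,t\}$, which is anticomplete to $(V(P)-s)\cup C_2$. So they change only adjacencies within $W$. We obtain, inside $W$, an induced path $Q$ from $s$ to $t$ and a connected set $C$ anticomplete to $Q$, with $\pw(G[C])>q$.

Take a shortest path in $G[W]$ from $V(Q)$ to $N(C)$, and delete its first vertex. What remains is a nonempty induced path $R$, say from $w$ to $u$, disjoint from $Q$ and $C$. On this path, only $w$ has neighbors in $Q$, and only $u$ has neighbors in $C$. Restrict to the union of $P$, $Q$, $R$, $C$, and $C_2$.

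Now $C$ is a bristle at $u$ and $C_2$ is a bristle at $t$. Both have path-width greater than $q=p+i\Theta$. By the induction hypothesis, applied to each in turn, we can replace them by $(i-1)$-trees planted at $u$ and at $t$. Let $r_u$ and $r_t$ be the roots of the two subdivisions of $T_{i-1}$.

\smallskip\noindent\textbf{The branch vertex.}
Apart from these two subdivisions, the graph consists of a path from $v$ through $Q$ to $r_t$, a path of length at least $2$ from $w$ to $r_u$, and the edges between $w$ and $Q$. Let $a$ and $b$ be the first and last neighbors of $w$ on $Q$.
\begin{itemize}
\item If $a=b$, then the graph is an $i$-tree with root $a$.
\item If $a$ and $b$ are distinct and nonadjacent, delete the vertices of $Q$ strictly between them. We obtain an $i$-tree with root $w$.
\item If $a$ and $b$ are adjacent, then $G$ is of kind (a), because fundamental graphs are bipartite. The neighbors of $w$ are $a$, $b$, and a vertex $w'\ne r_u$ on the path to $r_u$. Apply the local complementation at $w$ and delete $w$. This removes $ab$ and adds $aw'$ and $bw'$. We obtain an $i$-tree with root $w'$.
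\end{itemize}
In each case the stem contains $P$, so the tree is planted at $v$. No move involved $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Since $c_{j-1}\ge k\ge1$, we have $\Delta\le4c_{j-1}$ and
\[\Theta\le28kc_{j-1}+11k\le40kc_{j-1}.\]
Hence $(h+1)\Theta\le c_j$. Suppose that an admissible $G$ has $\pw(G)>p+c_j$. Apply Proposition~\ref{prop:grow} with $i=h$ to a component of maximum path-width. It gives an induced subdivision of $T_h$ in an equivalent presentation, contrary to freeness.
\end{proof}

A hierarchy of width at most $k$ has type $(k,0)$. So we have proved the following.

\begin{THM}\label{thm:pres}
Let $k\ge1$ and $h\ge0$. If a presentation $G$ has a hierarchy of width at most $k$ and $\pw(G)>k(40k(h+1))^k$, then some presentation equivalent to $G$ has a subdivision of $T_h$ as an induced subgraph.
\end{THM}

\section{Application to linear rank-width of graphs}\label{sec:graph}

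Theorem~\ref{thm:explicit} is Theorem~\ref{thm:pres} for presentations of kind (a). To remove the bound on rank-width, we use the following result. A \emph{circle graph} is an intersection graph of chords of a circle. Every tree is a circle graph.

\begin{THM}[Geelen, Kwon, McCarty, and Wollan~\cite{GKMW23}]\label{thm:grid}
For every circle graph $H$ there is an integer $k$ such that every graph of rank-width greater than $k$ has a vertex-minor isomorphic to $H$.
\end{THM}

The next lemma is routine; compare~\cite{KK18}.

\begin{LEM}\label{lem:trees}
Every tree $T$ with $n$ vertices is a vertex-minor of every subdivision of $T_{2n-2}$.
\end{LEM}
\begin{proof}
We first show that, for any choice of a root, $T$ is a minor of $T_{n-1}$ with the root of $T_{n-1}$ in the branch set of the root of $T$. This is clear for $n=1$. Otherwise, delete an edge at the root of $T$. Root the two resulting trees at the ends of this edge, and embed them by induction in the two copies of $T_{n-2}$. Then add the root of $T_{n-1}$ to the branch set of the root of $T$.

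A subdivision of $T_{2n-2}$ has a subtree that is a subdivision of $T_{n-1}$ in which every edge is subdivided at least once. Subtrees of a tree are induced subgraphs.

Let $u$ be a vertex of degree two in a tree $F$, with neighbors $a$ and $b$. Then $(F*u)-u$ replaces the path $aub$ by an edge, and $(F*u*a*u)-\{u,a\}$ contracts this path to a vertex. Use the first operation to shorten each subdivided edge to length two. Then keep the subtree used by the minor. Apply the second operation to the edges that must be contracted, and the first to the others.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $n=|V(T)|$, and let $k\ge1$ be given by Theorem~\ref{thm:grid} for $T$. A graph with no vertex-minor isomorphic to $T$ has rank-width at most $k$. By Theorem~\ref{thm:explicit} with $h=2n-2$ and Lemma~\ref{lem:trees}, its linear rank-width is at most $k(80kn)^k$.
\end{proof}

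\begin{COR}
The graphs with no vertex-minor isomorphic to a graph $H$ have bounded linear rank-width if and only if $H$ has rank-width at most $1$.
\end{COR}
\begin{proof}
Kwon and Oum~\cite{KO14} proved that the graphs of rank-width at most $1$ are exactly the vertex-minors of trees. If $H$ is such a graph, apply Theorem~\ref{thm:graph}. Otherwise the class contains all trees, which have unbounded linear rank-width~\cite{AK15}.
\end{proof}

\section{Application to path-width of matroids}\label{sec:matroid}

Let $G$ be the fundamental graph of a matroid with respect to a basis $B$. If $B\triangle Z$ is a basis, then $G[Z]$ has a perfect matching. If $G[Z]$ has exactly one perfect matching, then $B\triangle Z$ is a basis. These are classical facts; see~\cite[Chapter~39]{Sch03}. A forest has at most one perfect matching. Hence, if $G$ is a forest, then $G$ and $B$ determine the matroid.

For a tree $T$, the edges at the apex form a basis of $M(T^+)$. The corresponding fundamental graph is obtained from $T$ by subdividing each edge once, with the original vertices representing the basis.

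\begin{proof}[Proof of Theorem~\ref{thm:matroid}]
By Theorem~\ref{thm:pres}, the matroid $M$ has a basis $B$ whose fundamental graph contains an induced subdivision of $T_{2h}$. Color each vertex of $T_{2h}$ red if its image lies in $B$, and blue otherwise.

Every such coloring of $T_{a+b}$ contains a subdivision of $T_a$ whose original vertices are all red, or a subdivision of $T_b$ whose original vertices are all blue, with the ancestor relation preserved. This is clear if $a=0$ or $b=0$. Otherwise, assume by symmetry that the root is red, and apply induction with $(a-1,b)$ to the two subtrees below it.

Replacing $(M,B)$ by its dual if necessary, we obtain an induced subdivision $F$ of $T_h$ whose original vertices all lie in $B$. Every vertex of $F$ outside $B$ has degree two in $F$. Thus $F$ arises by subdividing each edge of a tree $T$ once, where $V(T)=V(F)\cap B$ and $T$ is a subdivision of $T_h$.

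The restriction of the presentation to $V(F)$ is a minor of $M$ with fundamental graph $F$. By the remarks above, this minor is isomorphic to $M(T^+)$. Finally, $T_h^+$ is a minor of $T^+$.
\end{proof}

For Corollary~\ref{cor:field}, we need the grid theorem for representable matroids.

\begin{THM}[Geelen, Gerards, and Whittle~\cite{GGW07}]\label{thm:mgrid}
For every finite field $\F$ and every planar graph $H$, there is an integer $k$ such that every $\F$-representable matroid of branch-width greater than $k$ has a minor isomorphic to $M(H)$.
\end{THM}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
Suppose that the class contains neither $M(T_h^+)$ nor $M^*(T_h^+)$. Since $T_h^+$ is planar, Theorem~\ref{thm:mgrid} bounds the branch-width of the class. Theorem~\ref{thm:matroid} then bounds its path-width.

Conversely, the connectivity function of a binary matroid is the cut-rank function of its fundamental graph~\cite{Oum05}. So the common path-width of $M(T_h^+)$ and $M^*(T_h^+)$ is the linear rank-width of a subdivision of $T_h$. By~\cite{AK15}, this tends to infinity with $h$.
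\end{proof}

\section{Discussions}\label{sec:disc}

For fixed $k$, the bound in Theorem~\ref{thm:explicit} is a polynomial of degree $k$ in $h$. The tree $T_{h-1}$ shows that any bound must grow at least linearly in $h$. Our degree comes from Lemma~\ref{lem:one}, which pays for a complete tree of the previous induction level at every step.

\begin{QUE}
Can the bounds in Theorems~\ref{thm:explicit} and~\ref{thm:matroid} be replaced by $O(k(h+1))$?
\end{QUE}

Dabrowski et al.~\cite{DDJ21} showed that Theorem~\ref{thm:graph} fails for pivot-minors whenever $T$ is not a caterpillar. Our proof does not settle the remaining case, because Lemma~\ref{lem:detach} uses local complementations that need not combine into pivots.

\begin{QUE}[Dabrowski et al.~\cite{DDJ21}]
If $T$ is a caterpillar, do the graphs with no pivot-minor isomorphic to $T$ have bounded linear rank-width?
\end{QUE}

\end{document}
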